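\documentclass[12pt]{article}
\usepackage{geometry,amssymb,amsmath,amsthm,enumerate,hyperref,titlesec}
\renewcommand{\thesubsection}{(\thesection\alph{subsection})}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\indent\thesubsection\ }{0pt}{}
\DeclareMathOperator{\Coh}{\mathsf{Coh}}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hig}{Hig}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\re}{Re}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\sX}{\mathsf{X}}
\swapnumbers
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}

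\title{Local Mirror Symmetry and a Converse to the Fano/Landau--Ginzburg Correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Suppose that the derived category of a smooth projective variety $Y$ is the Fukaya category of a regular function on an affine log Calabi--Yau variety with maximal boundary, for instance of a Laurent polynomial. We prove that $Y$ is weak Fano. We also prove that a smooth projective toric variety has an algebraic Landau--Ginzburg mirror of its own dimension, log Calabi--Yau or not, if and only if it is weak Fano. Both results rest on a general local mirror theorem: Homological Mirror Symmetry for $Y$ implies Homological Mirror Symmetry for the canonical bundle of $Y$ with a divisor removed.
\end{abstract}
\tableofcontents

\section{Introduction}
For a Fano variety $Y$, Homological Mirror Symmetry predicts an affine variety $X$, a regular function $W\colon X\to\C$ and an equivalence
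\begin{equation}\label{eq:hms}
\Coh(Y)\simeq\W(X,W)
\end{equation}
between coherent complexes on $Y$ and the partially wrapped Fukaya category. In the standard examples $X$ is a torus or, more generally, log Calabi--Yau with maximal boundary.

If the $A$-model may be any Weinstein sector, positivity of $-K_Y$ plays no role. There are mirrors for all smooth projective toric varieties \cite{Kuw20,GPS24M} and for rational surfaces with a very negative anticanonical cycle \cite{HK22}. Liu and Rho \cite{LR26} build mirrors of projective bundles $\mathbb{P}(\OO\oplus L)$ as mapping cylinders. For algebraic functions the situation is different. The Hori--Vafa potential of the Hirzebruch surface $\mathbb{F}_a$, $a\geq 3$, has too many critical points, and one recovers $\Coh(\mathbb{F}_a)$ only by discarding some of them \cite{AKO08,BDFKK15}. Liu and Rho ask how their mirror of $\mathbb{F}_a$ is related to this potential \cite[Question 1.11]{LR26}. One might hope that a better function on a better affine surface would do. This leads to a general question.

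\begin{ques}\label{Q:converse}
Which smooth projective varieties are mirror to a regular function on an affine variety?
\end{ques}

We approach it through local mirror symmetry in the original sense of \cite{CKYZ99}, which concerns the total space $K_Y$ of the canonical bundle. The mapping cylinder of \cite{LR26} has a stop, and needs as input a symplectomorphism mirror to the line bundle. The classical local mirror is instead the conic bundle
\[
V=\{uv=W(x)-c\}\subseteq X\times\C^2 .
\]

\begin{ques}\label{Q:local}
Does an abstract equivalence \eqref{eq:hms} determine the wrapped Fukaya category of $V$?
\end{ques}

Here is why the two questions are related. The cohomology of the structure sheaf of $K_Y$ is $\bigoplus_{k\geq0}H^*(Y,\omega_Y^{-k})$, so it records the positivity of $-K_Y$. If $V$ is mirror to a large enough open subset of $K_Y$, this cohomology sits inside the symplectic cohomology of $V$. But $V$ is affine, and the symplectic cohomology of an affine variety is strongly constrained.

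\subsection{Statement of the result.}
An \emph{algebraic model} of dimension $n$ consists of a smooth connected complex affine variety $X$ of dimension $n$, a nowhere vanishing algebraic volume form $\Omega$, which fixes the gradings, and a non-constant regular function $W$. We impose no condition on the critical points of $W$ or on its behaviour at infinity. The model is \emph{mirror} to a smooth connected complex projective variety $Y$ if there is a $\C$-linear equivalence \eqref{eq:hms}.

The model is \emph{logarithmic} if $\Omega$ has at most simple poles on a simple normal crossings compactification of $X$. This includes every affine log Calabi--Yau variety. In this case $\delta(X)$ denotes the largest number of components of the polar divisor passing through one point. We say that $X$ has \emph{maximal boundary} if $\delta(X)=n$. Recall that $Y$ is \emph{weak Fano} if $-K_Y$ is nef and big.

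\begin{thm}\label{thm:main}
Let $Y$ be mirror to a logarithmic model $(X,W)$ of dimension $n$. Then $\dim Y=n$, the anticanonical ring of $Y$ is finitely generated, and $-K_Y$ has Iitaka dimension $\delta(X)$. Moreover, $Y$ is weak Fano if and only if $X$ has maximal boundary.
\end{thm}

\begin{crl}\label{crl:bounded}
In each dimension, the smooth projective varieties mirror to logarithmic models with maximal boundary form a bounded family. If $\mathbb{P}(\OO_B\oplus L)$ is such a variety, then $-K_B+L$ and $-K_B-L$ are nef on $B$.
\end{crl}

Without any hypothesis on the poles of $\Omega$ we obtain asymptotic vanishing. For a general line bundle the sum in the next statement can grow like $k^{n+1}$.

\begin{thm}\label{thm:general}
Let $Y$ be mirror to an algebraic model of dimension $n=\dim Y$. Then for every $i>0$,
\[
\sum_{j=0}^k h^i(Y,\omega_Y^{-j})=O(k^n).
\]
\end{thm}

\subsection{Toric varieties and Hirzebruch surfaces.}
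For toric varieties this settles Question \ref{Q:converse} in the expected dimension.

\begin{crl}\label{crl:toric}
For a smooth projective toric variety $Y$ the following are equivalent:
\begin{enumerate}[\indent(i)]
\item $Y$ is weak Fano;
\item $Y$ is mirror to a Laurent polynomial;
\item $Y$ is mirror to an algebraic model of dimension $\dim Y$.
\end{enumerate}
\end{crl}

The implication from (i) to (ii) is known \cite{Kuw20,GS22,Zho20,GPS24M}, and the new part is that (iii) implies (i). In particular, for $a\geq3$ no regular function on an affine surface is mirror to $\mathbb{F}_a$. So the Hori--Vafa potential admits no algebraic correction, and the Weinstein mirrors of $\mathbb{F}_a$ in \cite{HK22,LR26} are not the sectors of algebraic models.

\subsection{Canonical bundles.}
Question \ref{Q:local} has a positive answer for all Weinstein sectors. If $\sX$ is a Weinstein sector with boundary $F\times\mathbb{R}$, its \emph{suspension} is the Weinstein manifold
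\[
\Sigma\sX=(\sX\times T^*S^1)\cup(F\times T^*D^2),
\]
where the two sectors are glued along their common boundary.

\begin{thm}\label{thm:local}
Let $\sX$ be a Weinstein sector of real dimension $2n$, and let $Y$ be a smooth projective variety of dimension $n$ with $\Coh(Y)\simeq\W(\sX)$. There is a section $s\in H^0(Y,\omega_Y^{-1})$ such that, viewing $s$ as a fibrewise linear function on $K_Y$,
\[
\W(\Sigma\sX)\simeq\Coh\big(K_Y\setminus\{s=1\}\big).
\]
If $\sX$ is the sector of an algebraic model, then $\Sigma\sX$ is deformation equivalent to the affine variety $\{uv=W-c\}$ for a suitable regular value $c$.
\end{thm}

This applies, for example, to all the rational surfaces treated in \cite{HK22}, most of which are neither toric nor Fano.

Suspensions were introduced into local mirror symmetry by Seidel \cite{Sei10}, who proved an embedding of compactly supported categories for toric del Pezzo surfaces. Wrapped and microlocal statements in toric situations appear in \cite{CPU16,Pom21,Gam21,FSZ26}. The closest to ours is the gluing argument of Fang--Sun--Zhou \cite{FSZ26}. Relations between suspensions and Keller's Calabi--Yau completions \cite{Kel11} were found in \cite{LU21,Li21}. The Floer theory behind Theorem \ref{thm:main} is due to Ganatra--Pomerleano \cite{GP20} and Pomerleano \cite{Pom21}, who explains his finiteness theorem as the mirror of being proper over an affine scheme. Theorem \ref{thm:general} refines McLean's growth obstruction to being affine \cite{McL12} by keeping track of the degree.

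We do not construct algebraic mirrors of non-toric weak Fano varieties. When the boundary is not maximal, we prove that $-K_Y$ is nef only under an extra hypothesis (Proposition \ref{prp:tame}).

\subsection{Structure of the paper.}
Section \ref{sec:proofs} deduces the theorems from statements proved afterwards. Section \ref{sec:algebra} contains three algebraic lemmas. Section \ref{sec:conic} identifies the suspension of an algebraic model with a conic bundle. Section \ref{sec:SH} proves the properties of symplectic cohomology that we use.

\section{Proof of the Theorems}\label{sec:proofs}
\subsection{Conventions and suspensions.}
Coefficients are in $\C$. The categories $\Coh$ and $\W$ are pre-triangulated and idempotent complete, and Fukaya categories are graded by a trivialization of the canonical bundle. Since $\Coh(Y)\simeq\Coh(Y)^{op}$, conventions about opposite categories do not matter. We use two groups of known facts.
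\begin{enumerate}[(F1)]
\item For Weinstein sectors, $\W$ takes products to tensor products, compatibly with inclusions, and takes gluing along a common boundary to a pushout. The category of the convex completion $\overline{\sX}$ is the quotient of $\W(\sX)$ by the image of the Orlov functor $\W(F)\to\W(\sX)$ \cite{GPS24S}.
\item For a Weinstein manifold $V$ of real dimension $2N$, the category $\W(V)$ is smooth and weakly Calabi--Yau of dimension $N$, and $SH^*(V)\cong HH^*(\W(V))$ as rings. The diagonal Lagrangian in $V^-\times V$ represents the diagonal bimodule \cite{Gan13,CDGG24,GPS24S}.
\end{enumerate}

Let $\sX$ be a Weinstein sector of real dimension $2n$. Put $\A=\Ind\W(\sX)$ and $\B=\Ind\W(F)$. The Orlov functor $f\colon\B\to\A$ has a continuous right adjoint $g$. Define $T$ and $\sigma$ by the exact triangle
\[
fg\longrightarrow\id\xrightarrow{\ \sigma\ }T .
\]
For an endofunctor $G$, let $\Hig(G)$ be the category of pairs $(E,\varphi\colon GE\to E)$; see \ref{sub:higgs}. For $m\geq2$ put
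\[
\Sigma_m\sX=(\sX\times T^*S^{m-1})\cup(F\times T^*D^m),
\]
so that $\Sigma_2\sX=\Sigma\sX$.

\begin{prp}\label{prp:suspension}
For $m\geq3$ we have $\Ind\W(\Sigma_m\sX)\simeq\Hig(T[m-2])$. The category $\Ind\W(\Sigma\sX)$ is the full subcategory of $\Hig(T)$ on the pairs for which $1-\varphi\sigma_E$ is invertible.
\end{prp}
\begin{proof}
The categories $\W(T^*S^{m-1})$ and $\W(T^*D^m)$ are generated by cotangent fibres, and the Orlov functor sends one fibre to the other. The second fibre has endomorphism algebra $\C$. For $m\geq3$ the first has endomorphism algebra $\C[t]$, free on a generator of degree $2-m$, and $t\mapsto0$ for degree reasons. For $m=2$ the algebra is $\C[z^{\pm1}]$, and $z$ maps to a non-zero scalar. Rescale $z$ so that this scalar is $1$ and put $t=1-z$.

Let $m\geq3$. By (F1), $\W(\Sigma_m\sX)$ is the pushout of
\[
\W(\sX)\otimes\C[t]\longleftarrow\W(F)\otimes\C[t]\longrightarrow\W(F).
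\]
Its ind-completion is the fibre product along the right adjoints. These are $(E,t)\mapsto(gE,gt)$ and $b\mapsto(b,0)$. Lemma \ref{lmm:higgs} identifies this fibre product with $\Hig(T[m-2])$, with $t=\varphi\sigma_E$. For $m=2$ we restrict the same fibre product to the full subcategories on which $1-t$ is invertible.
\end{proof}

The next statement is known for Lefschetz fibrations \cite{Sei17,Syl19} and for stops in cotangent bundles \cite{KL24}. We need it for arbitrary sectors, and the higher suspensions give a short proof.

\begin{prp}\label{prp:serre}
If $\W(\sX)\simeq\Coh(Y)$ with $Y$ smooth and projective, then
\[
T\cong(-)\otimes\omega_Y^{-1}[n-\dim Y].
\]
\end{prp}
\begin{proof}
Let $m\geq 3$. The forgetful functor $\Hig(T[m-2])\to\A$ is conservative and is right adjoint to the functor induced by $\W(\sX)\to\W(\Sigma_m\sX)$. So the image of $\W(\sX)$ generates $\W(\Sigma_m\sX)$. Hence for $E\in\Coh(Y)$ the pair $(E,0)$ is a module over $\W(\Sigma_m\sX)$ with finite-dimensional values. By smoothness it is perfect.

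Consider the bimodules $H(E,E')=\Hom(E,E')$ and $M(E,E')=\Hom(TE,E')$ over $\Coh(Y)$. By \eqref{eq:homs}, the bimodule $\Hom((E,0),(E',0))$ is $H\oplus M[1-m]$. In particular $M$ has finite-dimensional values, so it is an object of $\Coh(Y\times Y)$. By Serre duality each $TE$ is then coherent.

A smooth Calabi--Yau structure of dimension $N$ induces a bimodule isomorphism $\Hom(P,P')\cong\Hom(P',P)^\vee[-N]$ on modules with finite-dimensional values \cite[\S\S2.3, 3]{BD19}. Here $N=n+m-1$. Writing $M^*(E,E')=M(E',E)^\vee$, and similarly $H^*$, we obtain
\[
H\oplus M[1-m]\ \cong\ M^*[-n]\oplus H^*[-n][1-m].
\]
The four objects $H$, $M$, $H^*$, $M^*$ of $\Coh(Y\times Y)$ do not depend on $m$, and the Ext groups between them lie in a bounded range of degrees. For large $m$ the isomorphism is therefore diagonal, and $M\cong H^*[-n]$. If $S$ is the Serre functor, this reads $\Hom(TE,E')\cong\Hom(S^{-1}E[n],E')$. Thus $T\cong S^{-1}[n]$.
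\end{proof}

\begin{crl}\label{crl:dimension}
If $\W(\sX)\simeq\Coh(Y)$ and $\dim Y\neq n$, then $\W(\overline{\sX})=0$.
\end{crl}
\begin{proof}
Put $e=n-\dim Y$. Continuous endofunctors of $\QCoh(Y)$ are kernels on $Y\times Y$ \cite{Toe07}. So the iterate $\id\to T^k$ of $\sigma$ lies in $\Ext^{ke}(\OO_\Delta,\Delta_*\omega_Y^{-k})$, which vanishes for large $k$. By (F1), $\Ind\W(\overline{\sX})$ consists of the objects with $gE=0$. For these $\sigma_E$ and its iterates are invertible, so $E=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Now $T=(-)\otimes\omega_Y^{-1}$, and $\sigma$ is an element $s$ of $\Ext^0(\OO_\Delta,\Delta_*\omega_Y^{-1})=H^0(Y,\omega_Y^{-1})$. An object of $\Hig(T)$ is a module over the free associative algebra on $\omega_Y^{-1}$ in $\QCoh(Y)$. This algebra is $\bigoplus_{k\geq0}\omega_Y^{-k}$, the direct image of $\OO_{K_Y}$. Thus $\Hig(T)\simeq\QCoh(K_Y)$, and $\varphi\sigma_E$ is multiplication by the function $s$.

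By Proposition \ref{prp:suspension}, $\Ind\W(\Sigma\sX)\simeq\QCoh(K_Y\setminus\{s=1\})$. Taking compact objects proves the first assertion. The second is Proposition \ref{prp:conic}.
\end{proof}

In the rest of this section $V=\{uv=W-c\}$ and $Z=K_Y\setminus\{s=1\}$. The form $\Omega\wedge du/u$ extends to a nowhere vanishing form on $V$, since up to sign it is the residue of $\Omega\wedge du\wedge dv/(uv-W+c)$. Note that
\begin{equation}\label{eq:HZ}
H^i(Z,\OO)=\Big(\bigoplus_{k\geq0}H^i(Y,\omega_Y^{-k})\Big)\big[(1-s)^{-1}\big].
\end{equation}

\subsection{Logarithmic models.}
\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prp:finite}, $SH^0(X)\neq0$. So $\W(X)\neq0$ by (F2), and $\dim Y=n$ by Corollary \ref{crl:dimension}.

Let $\bar X$ be a simple normal crossings compactification of $X$. On $\bar X\times\mathbb{P}^1$ the divisor of $\Omega\wedge du/u$ has normal crossings and only simple poles. So this form has at most a simple pole along every divisorial valuation of the function field. Since $V$ is birational to $X\times\C^*$, its volume form is logarithmic. The dimension of the dual complex of the polar divisor is a birational invariant of the form \cite[Proposition 11]{dFKX17}. Hence $\delta(V)=\delta(X)+1$.

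Theorem \ref{thm:local} and (F2) give $SH^*(V)\cong HH^*(Z)$. We have $HH^0(Z)=\OO(Z)$, and $H^j(Z,\OO)$ is a direct summand of the $\OO(Z)$-module $HH^j(Z)$. By Proposition \ref{prp:finite}, the algebra $\OO(Z)$ is finitely generated of dimension $\delta(X)+1$, and each $H^j(Z,\OO)$ is a finite module over it.

Let $R$ be the anticanonical ring, so that $\OO(Z)=R[(1-s)^{-1}]$. Inverting $1-s$ does not change $R_+/R_+^2$, which is therefore finite-dimensional. Hence $R$ is finitely generated. Its dimension is $\delta(X)+1$, so $-K_Y$ has Iitaka dimension $\delta(X)$. In particular $-K_Y$ is big exactly when $\delta(X)=n$.

Suppose that $\delta(X)=n$. Then $Z\to\Spec\OO(Z)$ is generically finite, and it is proper by Lemma \ref{lmm:proper}. Suppose that all elements of $R_+$ vanish at a point $y\in Y$. Then $s(y)=0$, so the whole fibre of $K_Y$ over $y$ is a closed affine line in $Z$. Every function on $Z$ is constant on this line, which contradicts properness. So $-K_Y$ is semiample, and $Y$ is weak Fano.
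\end{proof}

\begin{proof}[Proof of Corollary \ref{crl:bounded}]
Smooth weak Fano varieties of a fixed dimension are bounded \cite{Bir21}. The two standard sections of $\mathbb{P}(\OO_B\oplus L)$ have normal bundles $L^{\pm1}$, so the anticanonical class restricts to $-K_B\pm L$ on them.
\end{proof}

\begin{prp}\label{prp:tame}
In Theorem \ref{thm:main}, suppose that the boundary of $\bar X$ is the polar divisor of $\Omega$ and is the support of an effective ample divisor $H$. Suppose also that the closure of a general fibre of $W$ is smooth and transverse to all boundary strata. Then $-K_Y$ is semiample, whatever the value of $\delta(X)$.
\end{prp}
\begin{proof}
The value $c$ can be taken arbitrarily large, hence general. Blow up $\overline{W^{-1}(c)}\times\{0\}$ in $\bar X\times\mathbb{P}^1$, with exceptional divisor $E$. The strict transform of the boundary of $X\times\C^*$ is an anticanonical simple normal crossings divisor with complement $V$. For large $k$ it is the support of the ample divisor $kH+k(\bar X\times\infty)+(\bar X\times0)-E$.

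For such a variety, all wrapped Floer groups are finite over $SH^0$ \cite[Theorem 1.1(c)]{Pom21}. This passes to cones and summands, so the sections of every coherent sheaf on $Z$ form a finite $\OO(Z)$-module. This again excludes a closed affine line on which all functions are constant.
\end{proof}

\subsection{Arbitrary models.}
\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $F_kSH^*(V)$ be the image of the Floer cohomology of a Hamiltonian of slope $k$. By Proposition \ref{prp:lower} there is a constant $C$ with
\[
\sum_{j=0}^kh^i(Y,\omega_Y^{-j})\leq C\dim F_{Ck}SH^{n+1+i}(V)+C .
\]
Since $n+1+i>\dim_\C V$, the right-hand side is $O(k^n)$ by Proposition \ref{prp:upper}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{crl:toric}]
If $Y$ is weak Fano, its fan comes from a coherent star triangulation of a convex polytope. The skeleton of a fibre of the Hori--Vafa polynomial is then the Legendrian of the coherent-constructible correspondence \cite{GS22,Zho20}, and (ii) follows from \cite{Kuw20,GPS24M}.

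A Laurent polynomial, with the invariant volume form on the torus, is a logarithmic model. So (ii) implies (iii) by Theorem \ref{thm:main}. Given (iii), Theorem \ref{thm:general} and Lemma \ref{lmm:toric} show that $-K_Y$ is nef. It is big on every projective toric variety.
\end{proof}

\section{Algebraic Preparations}\label{sec:algebra}
\subsection{Objects with a twisted endomorphism.}\label{sub:higgs}
Let $G$ be a continuous endofunctor of a presentable stable category $\A$. We define $\Hig(G)$ as the pullback of the arrow category $\A^{\Delta^1}\to\A\times\A$ along $(G,\id)$. The space of its objects lying over $E$ is the mapping space from $GE$ to $E$, and
\begin{equation}\label{eq:homs}
\Hom\big((E,\varphi),(E',\varphi')\big)=\operatorname{fib}\big(\Hom(E,E')\to\Hom(GE,E')\big),
\end{equation}
where the map is $a\mapsto a\varphi-\varphi'G(a)$. In particular $\Hig(\id[e])$ is the category of modules in $\A$ over a free algebra on one generator of degree $-e$.

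\begin{lmm}\label{lmm:higgs}
Let $f\colon\B\to\A$ have a continuous right adjoint $g$, and let $T$ be the cone of the counit. Then
\[
\Hig(T[e])\simeq\Hig(\id_\A[e])\times_{\Hig(\id_\B[e])}\B,
\]
where the two functors are $(E,t)\mapsto(gE,gt)$ and $b\mapsto(b,0)$. The projection to the first factor sends $(E,\varphi)$ to $(E,\varphi\sigma_E)$.
\end{lmm}
\begin{proof}
The descriptions of objects and morphisms above show that $G\mapsto\Hig(G)$ takes pushouts to pullbacks. Since $T$ is the pushout of $\id\leftarrow fg\to0$,
\[
\Hig(T[e])\simeq\Hig(\id_\A[e])\times_{\Hig(fg[e])}\Hig(0).
\]
By adjunction $\Hig(fg[e])\simeq\A\times_\B\Hig(\id_\B[e])$. Under this equivalence, the functor from $\Hig(0)=\A$ is the base change of $b\mapsto(b,0)$. Pasting the two pullback squares gives the result.
\end{proof}

\subsection{A criterion for properness.}
\begin{lmm}\label{lmm:proper}
Let $Z$ be a smooth connected quasi-projective variety. Suppose that $\OO(Z)$ is finitely generated, that $Z\to S=\Spec\OO(Z)$ is generically finite, and that every $H^j(Z,\OO)$ is a finite $\OO(Z)$-module. Then $Z\to S$ is proper.
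\end{lmm}
\begin{proof}
Embed $Z$ as a dense open subset of a smooth variety $Z'$, projective over $S$, such that $E=Z'\setminus Z$ is a divisor. Suppose that $E\neq\emptyset$, and let $\eta$ be a generic point of its image in $S$. Base change everything to the local ring $(\OO_\eta,\mathfrak m)$. Its dimension $d$ is positive because the map is generically finite. Now $Z'$ is regular and integral of dimension $d$, its fibres have dimension less than $d$, and $E$ lies in the closed fibre. In the exact sequence
\[
H^{d-1}(Z,\OO)\longrightarrow H^d_E(Z',\OO)\longrightarrow H^d(Z',\OO)
\]
the first term is finitely generated and the last term is zero. The middle term is $\mathfrak m$-power torsion, so it is killed by a power of $\mathfrak m$.

On the other hand, $H^d_E(Z',\OO)=\varinjlim H^{d-1}(kE,\OO_{kE}(kE))$. Serre duality on the proper Gorenstein schemes $kE$ identifies its Matlis dual with $\varprojlim H^0(kE,\omega_{Z'}|_{kE})$. This is the module of sections of $\omega_{Z'}$ on the formal completion along $E$. Non-zero elements of $\mathfrak m$ act injectively on it, because completion is flat. It contains $H^0(Z',\omega_{Z'})$, which is non-zero because $Z'$ is generically finite over an affine base. So it is not killed by any power of $\mathfrak m$, a contradiction.
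\end{proof}

\subsection{A criterion for nefness.}
The induction in the next proof is borrowed from Kuiper's treatment of tight sets \cite{Kui80}.

\begin{lmm}\label{lmm:toric}
Let $Y$ be a smooth projective toric variety of dimension $n$. If $\sum_{j=0}^kh^i(Y,\omega_Y^{-j})=o(k^{n+1})$ for every $i>0$, then $-K_Y$ is nef.
\end{lmm}
\begin{proof}
Let $S$ be the union, over the cones of the fan, of the simplices spanned by $0$ and the primitive ray generators $v$ of the cone. The class $-K_Y$ is nef exactly when $S$ is convex. Let $\Gamma$ be a proper face of the convex hull of $S$. Consider the real characters $m$ such that $\langle m,v\rangle<-1$ for $v\in\Gamma$ and $\langle m,v\rangle>-1$ for the other generators. They form an open set $U$. It is non-empty, as one sees by rescaling a supporting functional of $\Gamma$.

By Demazure's formula \cite[Theorem 9.1.3]{CLS11}, every lattice point of $jU$ contributes $\widetilde H^{i-1}(S\cap\Gamma;\C)$ to $H^i(Y,\omega_Y^{-j})$. For large $j$ the number of these points is at least a positive constant times $j^n$. So $S\cap\Gamma$ is acyclic.

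We show by induction on $\dim\Gamma$ that $\Gamma\subseteq S$. This is clear for vertices. If $\partial\Gamma\subseteq S$ but $S$ misses a point of $\Gamma$, then $S\cap\Gamma$ retracts onto the sphere $\partial\Gamma$, contradicting acyclicity. So $S$ contains the boundary of its convex hull. Being star-shaped, it is convex.
\end{proof}

\section{Conic Bundles as Suspensions}\label{sec:conic}
We abbreviate plurisubharmonic to psh. An exhausting strictly psh function with compact critical set defines a Weinstein manifold, by completing a large sublevel set. A family of such functions whose critical points stay in a compact set gives a deformation.

\subsection{The sector of a regular function.}\label{sub:sector}
The sector of $(X,W)$ is obtained from a large domain in $X$ by removing a product neighbourhood of a distant fibre \cite{GPS20}. We need a holomorphic version of this construction.

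Embed $X$ as a closed subvariety of an affine space, and put $\psi=1+|x|^2$. On a smooth real algebraic set $\psi$ has finitely many critical values, and in a semialgebraic family the largest one grows at most polynomially. So there are $\ell\geq1$ and $R_0$ with the following property.
\begin{itemize}
\item[$(*)$] $W$ has no critical value of modulus at least $R_0$. For real $\rho\geq R_0$, the restrictions of $\psi$ to $X$, to $\{|W|=\rho\}$ and to $W^{-1}(\rho)$ have no critical value in $[\rho^\ell/2,\infty)$.
\end{itemize}
Fix $R\gg R_0$, and put $C=R^\ell$ and $F=W^{-1}(R)$. Since $F$ is Stein, a neighbourhood of it has a holomorphic retraction $r$ onto $F$. Near any compact subset of $F$, the map $(r,W)$ is a product decomposition. Put $\psi_F=\psi\circ r$.

Fix a small $\eta>0$. Choose $\epsilon>0$ so small that on $\{|W-R|\leq\epsilon,\ \psi\leq C+1\}$ the product decomposition is defined and $|\psi-\psi_F|<\eta/8$. By $(*)$ we can also require that, at the points of this set with $\psi\geq C-1$, some vector tangent to the fibre of $W$ increases both $\psi$ and $\psi_F$.

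Choose a real M\"obius coordinate $z$ identifying $\{|w|\leq R\}$ with the unit disc, such that $z(R)=1$ and $z$ is $C^1$-close to $-1$ on $\{|w-R|\geq\epsilon\}$. We also write $z$ for $z\circ W$. Define
\[
\tilde\psi=\begin{cases}\psi-\eta(\re z+\tfrac12),&\re z\leq-\tfrac34,\\ \widetilde{\max}\big(\psi-\eta(\re z+\tfrac12),\ \psi_F\big),&\re z\geq-\tfrac34,\end{cases}
\]
where $\widetilde{\max}$ is a regularized maximum of width $\eta/8$. This function is smooth and psh, and it equals $\psi_F$ where $\re z\geq-1/4$. Inside $\{\psi\leq C+1\}$ put
\[
P=\{|z|<1,\ \tilde\psi<C\},\qquad\Phi=-\log(C-\tilde\psi)-\log(1-|z|^2).
\]
The function $\Phi$ is exhausting and strictly psh on $P$. Over $\{\re z>-1/4\}$ the manifold $P$ is the product of $F^\circ=F\cap\{\psi<C\}$ with the base, and $\Phi$ is a sum of functions on the factors. So the Liouville field is tangent to $\{\re z=0\}$, and this hypersurface cuts the completion of $P$ into two sectors. The right one is $F\times\C_{\re\geq0}$. The left one is the sector $\sX$ of the model, and $\W(X,W)=\W(\sX)$.

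\subsection{Changing the domain.}
Let $c\in(R-\epsilon,R)$ be the point with $z(c)=1/2$. Put $F_c=W^{-1}(c)$ and $V=\{uv=W-c\}$.

Call a compact set $K=\{f_1\leq0,\dots,f_q\leq0\}\subseteq X$ \emph{admissible} if the $f_i$ are smooth and psh near $K$, and at each boundary point some tangent vector increases all the $f_i$ vanishing there. At points of $F_c$ we require this vector to be tangent to $F_c$. Let $V_K\subseteq V$ be the preimage of the interior of $K$. A \emph{potential} on $V_K$ is a strictly psh function
\[
\sum_ig_i(f_i)+\phi+\alpha|u|^2+\beta|v|^2 ,
\]
where the $g_i$ are convex and increase to $+\infty$ at $0$, and $\phi$, $\alpha>0$, $\beta>0$ are smooth near $K$.

\begin{lmm}\label{lmm:domain}
The set $\bar P$ is admissible, and any potential on $V_{\bar P}$ defines a Weinstein manifold deformation equivalent to $V$. Likewise $(P,\Phi)$ is deformation equivalent to $X$.
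\end{lmm}
\begin{proof}
\textbf{Step 1.} At a critical point of a potential we have $\alpha|u|^2=\beta|v|^2$, which bounds $u$ and $v$. The map $V\to X$ is a submersion except where $u=v=0$, and there its differential has image $TF_c$. So the increasing vectors along $\partial K$ lift to $V$. Along a local extension of such a lift, the derivative of $\sum g_i(f_i)$ tends to $+\infty$ at the boundary, while the other terms have bounded derivative.

The critical set is therefore compact, locally uniformly in families. Convex combinations of potentials are potentials. Hence the deformation class of $V_K$ does not depend on the potential, and it is constant in families of admissible sets.

\textbf{Step 2.} Let $h=\widetilde{\max}(\ell\log|W|,\log\psi)$, regularized with width $\log2$. This is a smooth exhausting psh function on $X$. By $(*)$, neither $h$ nor $h|_{F_c}$ has a critical point above some level $a<\log C$. In particular $K_0=\{h\leq\log C\}$ is admissible. For $g$ convex and increasing, consider
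\[
\Psi_t=\psi+|u|^2+|v|^2+t\,g(h),\qquad0\leq t\leq1 .
\]
The function $\Psi_0$ defines the standard structure on $V$.

The critical points of all $\Psi_t$ lie in one compact set. Over $F_c$ this follows from $(*)$. If it failed elsewhere, the curve selection lemma would give a semialgebraic curve tending to infinity in $X$, at each point of which
\[
\lambda\,d\psi+2\,d|W-c|+\mu\,d|W|=0
\]
for some $\lambda\geq1$ and $\mu\geq0$, with $\mu=0$ unless $|W|^\ell\geq\psi/2$. If $W$ is unbounded on the curve, all three functions eventually increase along it. If $W$ is bounded, then eventually $\mu=0$, and both $\psi$ and $\psi+2|W-c|$ increase. Either case is a contradiction.

By the argument of Step 1, we can take $g$ so steep that $\Psi_1$ has no critical point with $h\geq a$. Steepening $g$ further beyond $a$, we arrange that a sublevel set containing all critical points lies over the interior of $K_0$. Outside this sublevel set we modify $g$ so that it tends to infinity at $\log C$. This shows that $V$ is deformation equivalent to $V_{K_0}$.

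\textbf{Step 3.} We join $K_0$ to $\bar P$ through admissible sets. First impose the inequalities $|W|\leq R$ and $\psi\leq C$, and relax the inequality on $h$ until it disappears. This preserves admissibility by $(*)$. Next replace $\psi$ by $\psi-t\eta(\re z+\frac12)$ for $0\leq t\leq1$. Finally take the regularized maximum with $\psi_F-t$, where $t$ decreases from $2\eta$ to $0$.

In the last two moves, admissibility over $\{|w-R|\geq\epsilon\}$ holds because $z$ is $C^1$-close to a constant. Over $\{|w-R|\leq\epsilon\}$ we use the vertical vector increasing $\psi$ and $\psi_F$, adding a small multiple of a vector increasing $|W|$ where $|W|=R$. The statement for $X$ follows by omitting $u$ and $v$ throughout.
\end{proof}

\subsection{The decomposition.}
\begin{prp}\label{prp:conic}
The affine variety $V$, graded by $\Omega\wedge du/u$, is deformation equivalent to $\Sigma\sX$.
\end{prp}
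\begin{proof}
Over the closed disc, multiply $v$ by a unit so that the equation becomes $uv=z-\frac12$. For a large constant $\Lambda$, the function $p_0=\log|z-\frac12|+\Lambda(\re z-\frac13)$ is less than $-1$ on $\{\re z=1/4\}$ and greater than $1$ on $\{\re z=2/5\}$. Let $p$ be $0$ for $\re z\leq1/4$, be $\widetilde{\max}(0,p_0)$ for $1/4\leq\re z\leq2/5$, and be $p_0$ for $\re z\geq2/5$. Then $p$ is subharmonic, so
\[
\chi=|u|^2+e^{2p}|u|^{-2}=|u|^2+e^{2p}\,|z-\tfrac12|^{-2}|v|^2
\]
is psh. The coefficient of $|v|^2$ is smooth and positive, and $\chi$ is strictly psh on the kernel of the differential of $V\to X$. So $\Phi+\chi$ is a potential on $V_{\bar P}$, and by Lemma \ref{lmm:domain} it computes $V$.

Over $\{\re z<1/4\}$, the coordinate $u$ identifies $V_{\bar P}$ with $P\times\C^*$, and the potential is $\Phi+|u|^2+|u|^{-2}$. Over $\{\re z>-1/4\}$, the manifold $V_{\bar P}$ is the product of $F^\circ$ with the standard Lefschetz fibration $z=uv+\frac12$, and the potential is again a sum of functions on the factors.

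Thus $\{\re z=0\}$ cuts the completion into two sectors. The left one is $\sX\times T^*S^1$. The right one is the product of $F$ with the sector of the standard Lefschetz fibration on $\C^2$, which is $T^*D^2$. The form $\Omega\wedge du/u$ gives the product grading on both pieces, since $dz\wedge du/u=dv\wedge du$.
\end{proof}

\section{Symplectic Cohomology of Affine Varieties}\label{sec:SH}
Let $V$ be any smooth affine variety of dimension $N$ with a nowhere vanishing volume form. Choose a simple normal crossings compactification whose boundary supports an ample divisor $\sum\kappa_iD_i$ with $\kappa_i>0$. Let $1-b_i$ be the order of the pole of the form along $D_i$.

For a vector $\mathbf v$ of non-negative integers with support $I$, put $w(\mathbf v)=\sum\kappa_iv_i$ and $b(\mathbf v)=\sum b_iv_i$. Let $S_I$ be the normal torus bundle of the open stratum of $\bigcap_{i\in I}D_i$, with $S_\emptyset=V$. Ganatra and Pomerleano \cite[Theorem 1.1]{GP20} construct a multiplicative spectral sequence converging to $SH^*(V)$, whose first page in total degree $j$ is
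\begin{equation}\label{eq:E1}
E_1^j=\bigoplus_{\mathbf v}H^{j-2b(\mathbf v)}(S_I)\,t^{\mathbf v}.
\end{equation}
The product adds exponents and multiplies classes after restricting to the common stratum. The filtration is by the weight $w(\mathbf v)$. It is a form of the action filtration, and classes coming from slope at most $k$ have weight $O(k)$ \cite[\S2]{GP20}.

\subsection{Finiteness.}
Suppose that the volume form is logarithmic, so that all $b_i\geq0$. Such compactifications are called log nef in \cite[Definition 3.1]{Pom21}. Pomerleano proves that the spectral sequence then degenerates in degree zero, that is, $\operatorname{gr}SH^0(V)\cong E_1^0$ \cite[Theorem 1.2 and its log nef version in \S4]{Pom21}. We recall the consequences we need; see also \cite[Corollary 4.22]{Pom21} and Hu--Shende \cite{HS26}.

\begin{prp}\label{prp:finite}
If the volume form is logarithmic, then $SH^0(V)$ is a non-zero finitely generated algebra of dimension $\delta(V)$, and each $SH^j(V)$ is a finite module over it.
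\end{prp}
\begin{proof}
The ring $E_1^0$ is the Stanley--Reisner ring of the dual complex of the components with $b_i=0$. It is finitely generated of dimension $\delta(V)$, so the same holds for $SH^0(V)$.

In a fixed degree $j$, the entries $v_i$ with $b_i>0$ are bounded. If $i\in I$ and $b_i=0$, multiplication by $t^{\mathbf e_i}\in E_1^0$ maps the summand of $\mathbf v$ onto that of $\mathbf v+\mathbf e_i$. So $E_1^j$ is a finite $E_1^0$-module. As $E_1^0$ consists of permanent cycles, $\operatorname{gr}SH^j(V)$ is a subquotient of this module and is finite too. Lifts of its generators generate $SH^j(V)$.
\end{proof}

\subsection{Growth in high degrees.}
\begin{prp}\label{prp:upper}
For any volume form and any $j>N$, we have $\dim F_kSH^j(V)=O(k^{N-1})$.
\end{prp}
\begin{proof}
It suffices to count the vectors of weight $O(k)$ contributing to \eqref{eq:E1}. Those with $|I|<N$ number $O(k^{N-1})$. If $|I|=N$, then $S_I$ is a finite union of $N$-tori, so a contribution requires $0<j-N\leq2b(\mathbf v)\leq j$. If $b$ vanishes on all vectors with support $I$, there is no contribution. Otherwise $\mathbf v$ lies on one of finitely many hyperplanes, which again leaves $O(k^{N-1})$ vectors.
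\end{proof}

For a lower bound we use the work of C\^ot\'e and Kartal \cite{CK21}. The category $\W(V^-\times V)$ is, up to summands, the quotient of a smooth and proper Fukaya--Seidel category $\mathcal C$ by the thick subcategory generated by one object $D$. Say that a morphism in the quotient has \emph{length} at most $k$ if it is represented by a roof whose denominator has a cone built from $D$ using shifts, sums, summands and at most $k$ cones. Composing with a fixed morphism increases length by a bounded amount.

C\^ot\'e and Kartal show that, up to linear rescaling, the length filtration on wrapped Floer cohomology has the same growth as the slope filtration \cite[\S6]{CK21}. They also compare the slope filtrations on $HW^*(\Delta,\Delta)$ and $SH^*(V)$ \cite[Proposition 6.11]{CK21}. They record these results for total dimensions. The comparison maps preserve degree, and we use the results in each degree separately.

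\begin{prp}\label{prp:lower}
Suppose that $\W(V)\simeq\Coh(Z)$, where $Z=K_Y\setminus\{s=1\}$ has dimension $N$. There is a constant $C$ such that for all $i$ and all $k\geq1$,
\[
\sum_{j=0}^kh^i(Y,\omega_Y^{-j})\leq C\dim F_{Ck}SH^{N+i}(V)+C .
\]
\end{prp}
\begin{proof}
By (F1) and (F2), $\W(V^-\times V)\simeq\Coh(Z\times Z)$, and the diagonal Lagrangian corresponds to $\OO_\Delta$. Let $\bar Z$ be the projective completion of $K_Y$, with divisor at infinity $Y_\infty$. Then
\[
U_k=H^i(\bar Z,\OO(kY_\infty))=\bigoplus_{j=0}^kH^i(Y,\omega_Y^{-j}).
\]
Multiplication by $1-s$ is injective on any non-negatively graded module, so $U_k$ embeds in $H^i(Z,\OO)$ by \eqref{eq:HZ}. The canonical bundle of $Z$ is trivial. By the Hochschild--Kostant--Rosenberg decomposition, multiplication by a fixed nowhere vanishing section of $\Lambda^NT_Z$ embeds $H^i(Z,\OO)$ in $\Ext^{N+i}(\OO_\Delta,\OO_\Delta)$. It is therefore enough to show that the image of $U_k$ in $\Ext^i(\OO_\Delta,\OO_\Delta)$ has length $O(k)$.

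Consider the functor $G\colon\Coh(\bar Z)\to\Coh(Z\times Z)$ given by $E\mapsto\Delta_*(E|_Z)$. Since $\Coh(\bar Z)$ is smooth and proper, $G$ is an object of $\Coh(\bar Z)^{op}\otimes\Coh(Z\times Z)$. Up to summands this category is a quotient of $\Coh(\bar Z)^{op}\otimes\mathcal C$. By the Neeman--Thomason theorem \cite{Nee92}, $G\oplus G[1]$ lifts to a functor $\tilde G\colon\Coh(\bar Z)\to\mathcal C$.

Objects supported on $Y_\infty$ are sent by $\tilde G$ into the thick subcategory generated by $D$. Since $\Coh(Y_\infty)$ has a strong generator \cite{Rou08}, the images of all line bundles on $Y_\infty$ are built from $D$ with a uniformly bounded number of cones. The cone of $\iota_k\colon\OO(-kY_\infty)\to\OO$ is an iterated extension of $k$ such line bundles.

View $a\in U_k$ as a map $\OO(-kY_\infty)\to\OO[i]$. The roof $\tilde G(a)\tilde G(\iota_k)^{-1}$ then has length $O(k)$. In the quotient it is an endomorphism of $\OO_\Delta\oplus\OO_\Delta[1]$ whose first diagonal entry is the image of $a$. Composing with the fixed inclusion and projection finishes the proof.
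\end{proof}

\end{document}
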